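\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{assumptionT}{Assumption T}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\newcommand\ind[1]{\mathbf{1}_{\{#1\}}}
\newcommand\av[1]{\left\langle #1\right\rangle}
\newcommand\win{w^{\mathrm{in}}}
\newcommand\wout{w^{\mathrm{out}}}
\newcommand\tin{t^{\mathrm{in}}}
\newcommand\tout{t^{\mathrm{out}}}
\newcommand\A{\mathsf{A}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{Large Urn Models with Local Choices on Tori Have a Logarithmic Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Balls are allocated one at a time to $N$ urns placed on a discrete torus of fixed dimension $d\ge2$. Each ball draws a random edge and joins its less loaded endpoint. We prove that, whatever the number of balls, the largest and the smallest loads differ by $O(\log N)$, with an exponential tail. No allocation algorithm achieves a smaller order. The same holds for the power of $r$ choices within neighborhoods of bounded size. The previous bounds for this algorithm were polynomial in $N$. The result confirms, for these tori, a prediction of Peres recorded by Bansal and Feldheim.

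The proof describes the system by the arrival times of the balls, which solve a monotone and conservative recursion driven by independent exponential variables. The difference of two solutions satisfies a degenerate energy inequality. A renormalization argument shows that the degeneracy disappears at large scales, and a De Giorgi iteration combined with concentration of measure gives the bound.
\end{abstract}

\maketitle

\hrule
\tableofcontents
\hrule

\section{Introduction}
Consider $N=L^d$ initially empty urns, located at the points of the torus $V=(\Z/L\Z)^d$. Balls arrive one by one. Each ball is shown a few urns which are close to one another and joins the least loaded of them, ties being broken uniformly. The two main instances are the following.
\begin{enumerate}
\item {\sc Greedy Graphical Allocation.}\\
The ball is shown the two endpoints of a uniform nearest-neighbor edge.
\item {\sc Local Power of $r$ Choices.}\\
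An urn $u$ is drawn uniformly, and the ball is shown $r$ urns sampled without replacement in a neighborhood $u+\mathcal H$ of fixed size.
\end{enumerate}
Let $\Gap(m)$ be the difference between the largest and the smallest load after $m$ balls. The question is whether comparisons between neighbors keep the whole system balanced when $m$ is arbitrarily large.

\subsection{Local Allocation Algorithms in the Literature}
When the choices are made among all urns, the maximal load exceeds the average by $O(\log\log N)$. See Azar et al.~\cite{ABKU} and Berenbrink et al.~\cite{BCSV}.

Our starting point is Sun and Robert~\cite{SR}, where choices are restricted to translation-invariant neighborhoods and urns are emptied at random times. They obtain a mean-field limit when the size of the neighborhoods goes to infinity. In this limit, and for a large average load, they show that $r$ choices keep a typical urn below $r/(r-1)$ times the average. We study the efficiency of local choices at high load in the case which mean-field methods do not reach: bounded neighborhoods, a finite system and the extreme loads. We do so for the standard model, in which urns are never emptied.

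This model was introduced on graphs by Kenthapadi and Panigrahy~\cite{KP}. Peres, Talwar and Wieder~\cite{PTW} bound its gap by a multiple of $\log N$ divided by the edge expansion. This is sharp on expanders, and gives $O(N^{1/d}\log N)$ on the torus. Olesker-Taylor, Sauerwald and Zanetti show that the mean load difference across an edge is bounded at equilibrium, see the account in~\cite{Oke1}. To our knowledge, no subpolynomial bound on the gap was known in any fixed dimension.

Bansal and Feldheim~\cite{BF} record a prediction of Peres: up to a factor $\log N$, the gap should be that of the Gaussian free field on the graph. They point out that it would then be polylogarithmic on high-dimensional grids. They also give a lower bound of order $\log N$ for every algorithm, and construct an algorithm with a polylogarithmic gap which uses the loads of distant urns. With such global information, Okechukwu~\cite{Oke2} obtains $O(\log^2N)$ on connected regular graphs of bounded degree.

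On the cycle, the gap of the greedy algorithm is at least of order $\sqrt N$, see Okechukwu~\cite{Oke1}. For the linear model in which the two loads of the selected edge are averaged, sharp bounds are known. See Alistarh et al.~\cite{ANS} and Kraizberg~\cite{Kra}.

\subsection{Results}
\subsection*{The Order of the Gap}
The following theorem holds for all local rules satisfying Assumption~T of Section~\ref{SecMod}, in particular for greedy graphical allocation.

\begin{theorem}[Logarithmic Gap]\label{main}
Let $d\ge2$. There are constants $c$, $C>0$, depending only on $d$ and on the local rule, such that, for all $L\ge C$, $m\ge0$ and $x\ge0$,
\[
\P\big(\Gap(m)>C(\log N+x)\big)\le e^{-x}.
\]
Moreover
\[
\lim_{L\to\infty}\ \inf_{m\ge N\log N}\P\big(\Gap(m)\ge c\log N\big)=1.
\]
\end{theorem}

The lower bound is a classical coupon collector estimate, and the new statement is the upper bound. It shows that the greedy algorithm is optimal on these tori, up to a constant factor, even among algorithms which see all the loads. The range of the free field is of order $\log N$ for $d=2$ and $\sqrt{\log N}$ for $d\ge3$, so the prediction of Peres holds for these graphs. By~\cite{Oke1}, the condition $d\ge2$ is necessary. We make no claim about general graphs.

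\subsection*{The Method}
Two obstacles have to be dealt with.
\begin{enumerate}
\item {\sc Irreversibility.}\\
No formula is available for the invariant distribution. We work instead with the time at which each urn receives its $k$th ball. These times are Lipschitz functions of independent exponential variables, and satisfy a deterministic energy inequality.
\item {\sc Degeneracy.}\\
An edge whose loads are far apart does not react to a small perturbation. Such edges could form barriers between parts of the torus. We first prove that the system forgets its past at a polynomial rate. A renormalization then rules out barriers and gives a Poincar\'e inequality.
\end{enumerate}

\subsubsection*{Literature}
Our representation is based on the random time change of Ethier and Kurtz~\cite[Chapter~6]{EK}. The contraction properties of monotone conservative maps go back to Crandall and Tartar~\cite{CT}. Okechukwu~\cite{Oke1} describes the motion of one additional ball by a product of averaging projections. This can be seen as an infinitesimal counterpart of our energy inequality, and it is used there for lower bounds. For reversible interfaces, fluctuations are classically bounded through parabolic equations, see Naddaf and Spencer~\cite{NS}. The idea of waiting until a degenerate edge becomes active appears in Mourrat and Otto~\cite{MO} and Dario~\cite{Dario}. The iteration over truncation levels is that of De Giorgi~\cite{DG}.

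\subsection{Outline of the Paper}
Section~\ref{SecMod} defines the model and the recursion, and Section~\ref{SecEvol} compares two of its solutions. Section~\ref{SecStat} gives first estimates at equilibrium. The Poincar\'e inequality is the subject of Section~\ref{SecPoin}. It is used in Section~\ref{SecStab} to show that a typical trajectory is stable under changes of the noise. Theorem~\ref{main} is proved in Section~\ref{SecGap}.

\section{The Stochastic Model}\label{SecMod}
\subsection{Choice Sets}
Fix $d\ge2$, $r\ge2$ and a finite list of $r$-element subsets of $\Z^d$, called patterns. Their translates in $V$, counted with multiplicity, form the set $\mathcal E$ of \emph{edges}. Every urn belongs to the same number $\Delta$ of edges. Each ball is shown an independent uniform edge. Let $\mathbf e_1,\dots,\mathbf e_d$ be the unit vectors, and put $\mathbf e_0=0$.

\medskip\hrule
\begin{assumptionT}[Topology]
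For each $1\le l\le d$, some pattern contains two points whose difference is $\mathbf e_l$.
\end{assumptionT}
\hrule\medskip

\noindent{\bf Examples.} The patterns $\{0,\mathbf e_l\}$ give greedy graphical allocation. The $r$-element subsets of $\mathcal H$ give the local power of $r$ choices. Assumption~T then holds if $\mathcal H$ is a cube $\{-R,\dots,R\}^d$, $R\ge1$, with or without its center.

\medskip

Throughout, $L$ is larger than a suitable constant. The constants $c$, $C>0$ may change from line to line and depend only on $d$ and the patterns, unless stated otherwise. We write $|\cdot|_p$ for the $\ell^p$ norm of a vector and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. For a random $X\in\R^{\mathcal E}$, $\|X\|_p^p$ is the mean of $\E|X_e|^p$ over the edges. For $f\in\R^{\mathcal E}$, $\overline f$ is the mean of its coordinates and
\[
\osc_uf=\max_{e\ni u}f_e-\min_{e\ni u}f_e .
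\]

\subsection{Representation by Arrival Times}
Give a Poisson clock of rate $1$ to each of the $r!$ orderings of each edge. When it rings, a ball is added to the first urn of minimal load in the ordering. The successive states are those of the allocation process.

The $k$th ball of urn $u$ is denoted by $z=(u,k)$, and $k$ is its \emph{level}. Let $T_z$ be its arrival time, and let $\theta_e(k)=\max_{u\in e}T_{u,k}$, with $\theta_e(0)=0$. At any instant, the clock of the ordering $(u_1,\dots,u_r)$ of $e$ works for the first missing ball of the list
\[
(u_1,1),\dots,(u_r,1),(u_1,2),\dots,(u_r,2),\dots
\]
A \emph{slot} of $z=(u,k)$ is an ordering of an edge $e\ni u$. It is \emph{leading} if $u$ comes first. If $u=u_j$, its clock works for $z$ between the times
\begin{equation}\label{slot}
\tin=\theta_e(k-1)\vee T_{u_1,k}\vee\dots\vee T_{u_{j-1},k}\quad\text{and}\quad\tout=\tin\vee T_z .
\end{equation}
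By the random time change representation~\cite{EK}, the loads are independent unit Poisson processes evaluated at their integrated rates. Hence there are i.i.d.\ exponential variables $(E_z)$ of mean $1$, the \emph{noise}, such that
\begin{equation}\label{rec}
\sum_{\text{slots of }z}(\tout-\tin)=E_z,\qquad \theta_e(k)=\theta_e(k-1)\vee\max_{u\in e}T_{u,k}.
\end{equation}

We call \emph{solution} any family satisfying~\eqref{slot} and~\eqref{rec} on an interval of levels, for some positive noise. Given any $\theta(k-1)\in\R^{\mathcal E}$ and $E_k=(E_{u,k})_{u\in V}$, a solution at level $k$ exists. Indeed, let each ordering of $e$ start at time $\theta_e(k-1)$ and work at unit speed for its first unfinished ball of level $k$, ball $z$ being finished when it has received the work $E_z$. Uniqueness is shown in Section~\ref{SecEvol}. A solution started from $\theta=0$ is said to have a \emph{flat start}.

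The smallest value of $\tin$ among the slots of $z$ is $\min_{e\ni u}\theta_e(k-1)$, and it is attained at a leading slot. Therefore
\begin{equation}\label{Tbound}
\frac{E_z}{r!\Delta}\le T_z-\min_{e\ni u}\theta_e(k-1)\le E_z .
\end{equation}
Along an ordering of $e$, the intervals $[\tin,\tout]$ of level $k$ are consecutive and fill $[\theta_e(k-1),\theta_e(k)]$. With $c_*=1/((r-1)!\Delta)$ and $\overline E_k$ the mean of $E_k$, this gives
\begin{equation}\label{mass}
\theta_e(k)-\theta_e(k-1)\le\sum_{u\in e}E_{u,k},\qquad \overline\theta(k)-\overline\theta(k-1)=c_*\overline E_k .
\end{equation}
We will use the centered field, its local mean, and the \emph{activity} of a ball,
\[
X(k)=\theta(k)-\overline\theta(k),\quad Y_u(k)=\frac1\Delta\sum_{e\ni u}X_e(k),\quad a_z=\Big(T_z-\max_{e\ni u}\theta_e(k-1)\Big)_+ .
\]
Note that $\sum_uY_u=0$, and that $a_z$ is the minimum of $\tout-\tin$ over the leading slots of $z$. For i.i.d.\ noise, $(X(k))$ is a Markov chain.

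\subsection{Concentration of Measure}
We use the following inequality of Talagrand~\cite{Tal}, with the constants of Maurey~\cite{Mau}. Let $E$ be a finite vector of i.i.d.\ exponential variables of mean $1$, let $\mathcal A$ be a Borel set of positive vectors, and let $x>0$. With probability at least $1-e^{-x}/\P(E\in\mathcal A)$, one can write
\begin{equation}\label{Tal}
E=E^0+\xi+\xi^1,\qquad E^0\in\mathcal A,\quad|\xi|_2\le6\sqrt x,\quad|\xi^1|_1\le9x .
\end{equation}
The references treat the symmetric exponential law, and our case follows by taking absolute values. By reducing their coordinates, we can give $\xi$ and $\xi^1$ the signs of $E-E^0$. Then $E^0+\xi$ is positive. A standard consequence is that, if $F$ has Lipschitz constant $\mathrm{Lip}(F)$ for $|\cdot|_2$, then
\begin{equation}\label{conc}
\P\big(|F(E)-\E F(E)|>t\big)\le C\exp\big(-ct/\mathrm{Lip}(F)\big).
\end{equation}

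\section{Evolution Equations for Two Solutions}\label{SecEvol}
This section is deterministic. Consider two solutions, the second one being marked with a prime. Put $w=\theta'-\theta$, $\tau_z=T'_z-T_z$ and $\xi=E'-E$. For a slot, $\win$ and $\wout$ denote the corresponding differences of $\tin$ and $\tout$. For any functions $F_e$, telescoping along the orderings gives
\begin{equation}\label{tele}
\sum_u\sum_{\text{slots of }(u,k)}\big(F_e(\wout)-F_e(\win)\big)=r!\sum_e\big(F_e(w_e(k))-F_e(w_e(k-1))\big).
\end{equation}

\begin{lemma}\label{gate}
For every ball $z$ the following properties hold.
\begin{enumerate}
\item[(a)] The sum of $\wout-\win$ over the slots is $\xi_z$. For each slot, $\wout$ lies between $\win$ and $\tau_z$, and $|\wout-\win|\le E_z+|\xi_z|$.
\item[(b)] Some leading slot has $\wout\ge\tau_z$, and some leading slot has $\wout\le\tau_z$.
\item[(c)] For each leading slot, either $\wout=\tau_z$ or $|\wout-\win|\ge a_z$.
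\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from~\eqref{rec}, from $\tout=\tin\vee T_z$ and from $0\le\tout-\tin\le E_z$. By~\eqref{Tbound}, some leading slot has $\tout=T_z$, and then $\wout\ge\tau_z$. Exchanging the solutions completes (b). For (c), we may assume $a_z>0$, so that $\tout=T_z$. In the primed solution the slot ends at $T'_z$ or has length zero. In the first case $\wout=\tau_z$. In the second case $\win-\wout=\tout-\tin\ge a_z$.
\end{proof}

These properties are unchanged if $(w,\tau,\xi)$ is replaced by $(-w,-\tau,-\xi)$. So are their consequences below.

If $\Phi$ is convex, with right derivative $\psi$, then for each slot
\begin{equation}\label{convex}
\Phi(\wout)-\Phi(\win)=\psi(\tau_z)(\wout-\win)-\int_{\wout}^{\win}\big(\psi(y)-\psi(\tau_z)\big)\,dy,
\end{equation}
and the integral is non-negative by (a). With~\eqref{tele}, we obtain
\begin{equation}\label{contr}
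\begin{aligned}
|w(k)|_1&\le|w(k-1)|_1+|\xi_k|_1,\\
|w(k)|_p&\le|w(k-1)|_p\quad\text{if }\xi_k=0,\quad 1\le p\le\infty .
\end{aligned}
\end{equation}

\subsection{The Energy Inequality}
We need two choices of $F_e$. In the \emph{linear case}, $F_e(y)=y$ and $\lambda=0$. In the \emph{truncated case}, $F_e(y)=(y-b_e)_+$, where $b\in\R^{\mathcal E}$ satisfies $\osc_ub\le\lambda$ for all $u$. Put $\phi_e(k)=F_e(w_e(k))$. For a slot of $z=(u,k)$ on the edge $e$, let
\[
P=F_e(\win),\quad Q=F_e(\wout),\quad R_e=F_e(\tau_z),\quad R=\min_{e\ni u}R_e,
\]
and $\omega=|\wout-\win|-|Q-P|\ge0$. In the linear case $\omega=0$. Define
\[
D_z=\sum_{\text{slots of }z}\big(|P-Q|\,|P-R_e|+R\,\omega\big),\qquad \widehat\phi_z=\max_{\text{slots of }z}|P|\vee|Q|,
\]
and $\mathcal S=\{z:\widehat\phi_z\ne0\}$. We call $D_z$ the \emph{dissipation} at $z$. Note that $\widehat\phi_z$ dominates $|\phi_e(k-1)|$ and $|\phi_e(k)|$ for $e\ni u$.

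Since $Q$ lies between $P$ and $R_e$, we have $D_z\ge\sum(P-Q)^2$. Consequently, for all slots of level $k$ on an edge $e$,
\begin{equation}\label{timevar}
P,\ Q\text{ and }\phi_e(k)\text{ are within }\sum_{v\in e}\sqrt{D_{v,k}}\text{ of }\phi_e(k-1).
\end{equation}
In the linear case, the description of $a_z$ as a minimum also gives
\begin{equation}\label{act}
(a'_z-a_z)^2\le D_z .
\end{equation}

\begin{prop}[Energy Inequality]\label{energy}
Let the levels range over $k_0<k\le k_1$, and put $\sigma=\sum_k|\xi_k|_2$. Then
\[
\max_k\sum_u\widehat\phi_{u,k}^2+\sum_zD_z\le C\Big(|\phi(k_0)|_2^2+\sigma^2+\sum_{z\in\mathcal S}\lambda\min(\lambda,E_z+|\xi_z|)\Big).
\]
Moreover, if $z=(u,k)$ and $a_z\ge1/2$, then
\begin{equation}\label{ellip}
\osc_u\phi(k-1)\le C\big(\sqrt{D_z}+D_z+\lambda\big).
\end{equation}
\end{prop}
\begin{proof}
We first check that $R(Q-P)=R(\wout-\win)-R\omega$. This is clear in the linear case, or if $R=0$, or if $\win\le\wout$. Otherwise $\win>\wout\ge\tau_z>b_e$, so that $Q-P=\wout-\win$ and $\omega=0$. Next, since $0\le R_e-R\le\lambda$,
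\begin{align*}
Q^2-P^2&=2R_e(Q-P)-\big((P-R_e)^2-(Q-R_e)^2\big)\\
&\le2R(Q-P)+2\lambda|P-Q|-|P-Q|\,|P-R_e| .
\end{align*}
Summing over the slots of $z$ yields
\[
\sum(Q^2-P^2)+D_z\le2R\,\xi_z+2\lambda\sum|P-Q| .
\]
By Lemma~\ref{gate}(a),
\[
2\lambda|P-Q|\le\tfrac14(P-Q)^2+4\lambda\min(\lambda,E_z+|\xi_z|)\ind{z\in\mathcal S}.
\]
By Lemma~\ref{gate}(b), $|R|\le\max_{e\ni u}|\phi_e(k-1)|+\sqrt{D_z}$. With~\eqref{tele} we get
\begin{multline*}
r!\big(|\phi(k)|_2^2-|\phi(k-1)|_2^2\big)+\frac12\sum_uD_{u,k}\\
\le C|\phi(k-1)|_2|\xi_k|_2+4|\xi_k|_2^2+C\sum_{z=(u,k)\in\mathcal S}\lambda\min(\lambda,E_z+|\xi_z|).
\end{multline*}
Sum over the levels, and absorb the term $C\sigma\max_k|\phi(k)|_2$ by Young's inequality. This bounds $\max_k|\phi(k)|_2^2+\sum_zD_z$, and~\eqref{timevar} gives the bound on $\widehat\phi$.

Assume now $a_z\ge1/2$ and take a leading slot, so that $P=\phi_e(k-1)$. By Lemma~\ref{gate}(c) there are three cases. If $\wout=\tau_z$, then $|P-R_e|=|P-Q|\le\sqrt{D_z}$. If $|P-Q|\ge1/4$, then $|P-R_e|\le4D_z$. If $\omega\ge1/4$, we are in the truncated case, $R\le4D_z$, and $P\le\sqrt{D_z}$ because $P$ or $Q$ vanishes. In all cases $|P-R|\le\sqrt{D_z}+4D_z+\lambda$, which proves~\eqref{ellip}.
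\end{proof}

Take the linear case with a common initial state. If $\xi=0$, all the $\wout$ vanish, and so does $\tau$ by Lemma~\ref{gate}(b). Solutions are therefore unique. In general $\sigma\le\sqrt s\,|\xi|_2$ over $s$ levels. With~\eqref{act}, this shows that for a fixed $\theta(0)$,
\begin{equation}\label{Lip}
X(s)\text{ and }(a_{u,k})_{u\in V,\,1\le k\le s}\text{ are }C\sqrt s\text{-Lipschitz in the noise, for }|\cdot|_2 .
\end{equation}

\subsection{A Heuristic Picture}
This paragraph is not used in the proofs. If all activities were at least $1/2$, Proposition~\ref{energy} would be the energy inequality of a heat equation with source $\xi$, whose flux saturates at large gradients. For $d\ge2$, a source with $|\xi|_2^2=O(\log N)$ moves the solution of such an equation by $O(\log N)$. By~\eqref{Tal}, perturbations of this size account for all events of probability $N^{-O(1)}$. The main work is to show that the balls of small activity do not spoil this argument.

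\section{First Estimates at Equilibrium}\label{SecStat}
From now on the noise is i.i.d.\ exponential, unless stated otherwise. Let $\mu_s$ be the law of $X(U)$ for a flat start, where $U$ is independent and uniform on $\{0,\dots,s-1\}$. Put $\psi_p(y)=|y|^p\sgn y$.

\subsection{Moments}
\begin{lemma}\label{potential}
Let $X$ have law $\mu_s$, or a translation-invariant stationary law with finite moments. Then, for every real $p\ge1$,
\[
\E\osc_u\psi_p(X)\le Cp\big(\|X\|_p^{p-1}+(8p)^{p-1}\big).
\]
\end{lemma}
\begin{proof}
The constant field $\overline\theta(k)$ is a solution for the noise equal to $\overline E_k$ at all urns. Its leading slots have length $h=c_*\overline E_k$. Take it as the unprimed solution and the actual process as the primed one. Then $w=X$, $\xi_z=E_z-\overline E_k$, and leading slots satisfy $\wout=(\win-h)\vee\tau_z$.

Let $x_-$ and $x_+$ be the minimum and the maximum of $X_e(k-1)$ over $e\ni u$. Put $x_*=|x_-|\vee|x_+|$ and $G=E_z+\overline E_k$. By~\eqref{Tbound}, $|\tau_z-x_-|\le G$. Also $h\le G$ and $|\xi_z|\le G$.

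Apply~\eqref{convex} with $\Phi(y)=|y|^{p+1}/(p+1)$. For a leading slot with $\win=x_+$, the integral is at least $h(\psi_p(x_+-h)-\psi_p(\tau_z))$. The sum of $\Phi(\wout)-\Phi(\win)$ over the slots of $z$ is therefore at most
\[
\psi_p(x_-)\xi_z-h\big(\psi_p(x_+)-\psi_p(x_-)\big)+3pG^2(x_*+G)^{p-1}.
\]
We have $(x_*+G)^{p-1}\le(x_*\vee8p)^{p-1}e^{G/8}$. The triple $(\xi_z,h,G)$ is independent of $X(k-1)$, with $\E\xi_z=0$, $\E h=c_*$ and $\E(G^2e^{G/8})\le C$. By~\eqref{tele} and translation invariance,
\begin{multline*}
\frac{r!}{N}\sum_e\E\big(\Phi(X_e(k))-\Phi(X_e(k-1))\big)+c_*\E\osc_u\psi_p(X(k-1))\\
\le Cp\big(\|X(k-1)\|_p^{p-1}+(8p)^{p-1}\big).
\end{multline*}
At equilibrium the first term vanishes. For a flat start its sum over $1\le k\le s$ is non-negative, and we conclude with Jensen's inequality.
\end{proof}

For a box $B=[0,\ell)^d\subset V$, $1\le\ell\le L$, define
\[
\Gamma_B=\max\Big(\min_{u\in B}Y_u,\ -\max_{u\in B}Y_u,\ 0\Big).
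\]

\begin{prop}\label{moments}
Under $\mu_s$, for $p\ge1$,
\begin{equation}\label{apriori}
\|X\|_p\le C_p\min\big(L,s^{1/(d+2)}\big).
\end{equation}
The chain $(X(k))$ has a translation-invariant stationary law $\pi$ with finite moments. Under $\pi$, with $C$ independent of $p\ge1$ and $\ell$,
\begin{equation}\label{local}
\|X\|_p\le C\big(\ell^dp+\|\Gamma_B\|_p\big).
\end{equation}
In particular, taking $B=V$, $\|X\|_p\le CNp$.
\end{prop}
\begin{proof}
By Assumption~T, two nearest neighbors belong to a common edge. Hence, if $e\ni0$,
\begin{equation}\label{path}
|\psi_p(X_e)-\psi_p(Y_u)|\le\sum_v\osc_v\psi_p(X),
\end{equation}
where $v$ runs along any lattice path from $0$ to $u$. Let $Y_B$ be the mean of $Y$ on $B$. For a flat start $\E Y_B=0$ by translation invariance, and $Y_V=0$. Relations~\eqref{Lip} and~\eqref{conc} give
\begin{equation}\label{box}
\|Y_B(k)\|_p\le C_p\sqrt{k/\ell^d}\;\ind{\ell<L}.
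\end{equation}
Take $\ell=\min(L,\lceil s^{1/(d+2)}\rceil)$, so that $\|Y_B\|_p\le C_p\ell$ under $\mu_s$. Since $|x-y|^p\le2^p|\psi_p(x)-\psi_p(y)|$, Relation~\eqref{path} and Lemma~\ref{potential} give
\[
\|X\|_p^p\le C_p\ell\big(\|X\|_p^{p-1}+1\big)+C_p\ell^p,
\]
and~\eqref{apriori} follows. The laws $\mu_s$ are thus tight, and the chain is Feller by~\eqref{contr}. Any limit point $\pi$ of $(\mu_s)$ is stationary and translation-invariant, and has finite moments.

For $e\ni0$, Relation~\eqref{path} also shows that $|X_e|^p\le\Gamma_B^p+\sum_{v\in B}\osc_v\psi_p(X)$. Hence, under $\pi$,
\[
\|X\|_p^p\le\|\Gamma_B\|_p^p+C\ell^dp\big(\|X\|_p^{p-1}+(8p)^{p-1}\big).
\]
If $\|X\|_p\ge\max(8p,2\|\Gamma_B\|_p)$, this gives $\|X\|_p\le C\ell^dp$. Relation~\eqref{local} is proved.
\end{proof}

We fix such a law $\pi$, and mark with a star the stationary solution indexed by $k\in\Z$. The state $X^*(k)$ is independent of the noise of the levels larger than $k$.

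\subsection{Loss of Memory}
The influence of the distant past is measured by the non-increasing function
\[
\mathcal V(s)=\E\Var\big(a^*_{0,s}\,\big|\,E_1,\dots,E_s\big).
\]
For $S$ a power of $2$, let $w^S$ be the difference of two solutions with the same noise, started at level $0$. The unprimed one has a flat start, and the primed one starts from an independent state of law $\mu_{4S}$.

\begin{lemma}\label{memory}
Let $\gamma>0$, and assume that $\|w^S(S)\|_2^2\le CS^{1-\gamma}$ for all $S$. If $a$ denotes the activities for a flat start at level $0$ and the noise of the stationary solution, then
\[
\frac1S\sum_{S<k\le2S}\E(a_{0,k}-a^*_{0,k})^2\le C_\gamma S^{-\gamma}\quad\text{and}\quad\mathcal V(s)\le C_\gamma s^{-\gamma}.
\]
The assumption holds for $\gamma=d/(d+2)$.
\end{lemma}
\begin{proof}
Let $a^{[s]}$ be the activity of the ball $(0,0)$ for a flat start at level $-s$. Let $U_j$, $j\ge0$, be independent of everything else and uniform on the integers of $(2^j,2^{j+1}]$. With $S=2^j$, the pair $(U_j,U_{j+1}-U_j)$ lies in $(S,\infty)\times[0,4S)$ and takes each value with probability at most $S^{-2}$. By~\eqref{act} and Proposition~\ref{energy}, applied to $w^S$ from level $S$ on,
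\[
\E\big(a^{[U_j]}-a^{[U_{j+1}]}\big)^2\le\frac4S\sum_{k>S}\E D_{0,k}\le\frac CS\|w^S(S)\|_2^2\le CS^{-\gamma}.
\]
In the same way, $\E(a^{[U_j]}-a^*_{0,0})^2\le C2^{-j}\|X^*\|_2^2$, which tends to $0$. The triangle inequality in $L^2$ gives the first claim. The second follows, since $a^{[k]}$ depends only on the last $2S$ levels of noise when $k\le2S$. The last claim is a consequence of~\eqref{contr} and~\eqref{apriori}.
\end{proof}

In particular $\mathcal V(s)\le Cs^{-1/2}$. Put $\chi(a)=(a-1)_+\wedge1$ and $\overline\chi=\E\chi(a^*_z)$. By~\eqref{Tbound},
\[
a^*_{u,k}\ge\frac{E_{u,k}}{r!\Delta}-\osc_uX^*(k-1).
\]
The two terms are independent, and the second has a bounded mean by Lemma~\ref{potential}. Hence $\overline\chi\ge c$. Since $a^*_{0,0}$ is independent of $E_1,\dots,E_s$, the covariance of $\chi(a^*_{0,0})$ and $\chi(a^*_{0,s})$ is at most $\mathcal V(s)^{1/2}$. By Chebyshev's inequality,
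\begin{equation}\label{LLN}
\P\Big(\frac1s\sum_{k=1}^s\chi(a^*_{0,k})\le\frac{\overline\chi}2\Big)\le Cs^{-1/4}.
\end{equation}

\section{A Poincar\'e Inequality in Space and Time}\label{SecPoin}
Given an integer $n$, \emph{block} $i$ is the set of levels $in<k\le(i+1)n$. All fields are extended periodically from $V$ to $\Z^d$. A site $x=(u,i)\in\Z^{d+1}$ is \emph{open} if $a^*_{u,k}\ge1$ for some $k$ in block $i$, and \emph{closed} otherwise. For a field $f=(f_e(i))$, put
\[
|\nabla^of|(u,i)=\osc_uf(i)\,\ind{(u,i)\text{ open}}+\sum_{e\ni u}|f_e(i+1)-f_e(i)| .
\]
Let $\Lambda_W(x)=x+[0,W)^{d+1}$. The average over the sites of a cube $\Lambda$ is denoted by $\av{\cdot}_\Lambda$. For an edge field, one also averages over the edges $e\ni u$.

Given a constant $C_P$, let $Z_W(x)\in[0,1]$ be the smallest non-negative number such that, for all $f$ with values in $[0,1]$,
\begin{equation}\label{Poin}
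\av{\big|f-\av f_{\Lambda_W(x)}\big|}_{\Lambda_W(x)}\le C_PW\av{|\nabla^of|}_{\Lambda_{2W}(x)}+Z_W(x).
\end{equation}
It depends only on which sites of $\Lambda_{2W}(x)$ are open, and its law does not depend on $x$.

\begin{theorem}[Poincar\'e Inequality]\label{ThPoin}
There are constants $C_P$, $n$ and $\kappa\in(0,1)$ such that $\E Z_W(x)\le CW^{-\kappa}$ for all $1\le W\le L$.
\end{theorem}

We first prove this under the condition that $\mathcal V$ decays with an exponent larger than $1/d$. Lemma~\ref{memory} provides such an exponent when $d\ge3$. The case $d=2$ is critical and requires a second step.

\subsection{Renormalization}
\begin{prop}\label{renorm}
There is a constant $C_P$ such that, for each $\gamma>1/d$, one can find $\kappa\in(0,1)$, $n_0$ and $C_\gamma$ with the following property. If $n\ge n_0$, $W\le L$ and
\[
\mathcal V(sn)\le s^{-\gamma}\quad\text{for }1\le s\le W^d,
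\]
then $\E Z_W(x)\le C_\gamma W^{-\kappa}$.
\end{prop}
\begin{proof}
Choose $\alpha\in(0,1/4]$ with $\gamma(d-4\alpha)\ge(1+\alpha)(1+2\alpha)+2\alpha$. Define
\[
W_{j+1}=\lceil W_j^{1+\alpha}\rceil,\qquad\eta_j=\frac{4W_j}{W_{j+1}},\qquad t_j=\frac{\sqrt{W_j}}{W_{j+1}}\asymp W_j^{-1/2-\alpha}.
\]
The integer $W_0$ is large, depending on $\gamma$. In particular, for all $j$, we have $2W_j\le W_{j+1}\le W_j^2$, $2^j\le W_j^{\alpha/2}$ and $d\eta_j<1$, and
\begin{equation}\label{prod}
\prod_j(1-2\eta_j)(1-d\eta_j)\ge1/2 .
\end{equation}
Since $Z_W\le1$, we may assume that $W$ is large. Let $J$ be the last index with $W_J\le W/10$. For a function $f$ on $\Z^{d+1}$, put $\A_jf(x)=\av f_{\Lambda_{W_j}(x)}$.

\medskip\noindent
\emph{Step 1. Defects.} Define
\[
\beta(u,i)=\Big(1-\frac2{\overline\chi n}\sum_{k\in\text{block }i}\chi(a^*_{u,k})\Big)_+,\qquad\beta_0(u,i)=\max_{0\le l\le d}\beta(u+\mathbf e_l,i),
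\]
and $\beta_{j+1}=2\big((\A_j\beta_j^2)^{1/2}-t_j\big)_+$. Then $\beta=1$ at closed sites, and
\begin{equation}\label{split}
\A_j\beta_j^2\le2t_j^2+\tfrac12\beta_{j+1}^2 .
\end{equation}
We prove by induction that
\begin{equation}\label{defect}
\|\beta_j(x)\|_2\le t_j/2,\qquad0\le j\le J .
\end{equation}
For $j=0$ this follows from~\eqref{LLN} if $n_0$ is large.

Assume it for some $j<J$, and let $G=(\A_j\beta_j^2(0))^{1/2}$, so that $\E G\le t_j/2$. Each map $\beta_l\mapsto\beta_{l+1}$ is $2$-Lipschitz in $\ell^2(\Z^{d+1})$, and $G$ depends only on $\beta_0$ in $\Lambda_{2W_j}(0)$. So, for two families of activities,
\begin{equation}\label{GLip}
(G-G')^2\le\frac{C4^j}{nW_j^{d+1}}\sum_{u\in[0,2W_j]^d}\ \sum_{0<k\le2W_jn}(a_{u,k}-a'_{u,k})^2 .
\end{equation}
Let $s=\lceil W_j^{d-4\alpha}\rceil\in[W_j,W^d]$. Let $\widehat G$ be the conditional expectation of $G$ given the noise of the levels $k>-sn$. Replacing $X^*(-sn)$ by an independent copy and using~\eqref{GLip}, we obtain
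\[
\|G-\widehat G\|_2\le C2^j\mathcal V(sn)^{1/2}\le CW_j^{\alpha/2-\gamma(d-4\alpha)/2}\le CW_j^{-\alpha/2}t_{j+1}.
\]
The variable $\widehat G$ is an average over the state at level $-sn$, and it involves at most $3sn$ levels of noise. By~\eqref{Lip} and~\eqref{GLip}, its Lipschitz constant is at most
\[
C2^j\big(s/W_j^{d+1}\big)^{1/2}\le CW_j^{-\alpha/2}t_j .
\]
Since $\beta_{j+1}(0)\le2|G-\widehat G|+2(\widehat G-\E\widehat G-t_j/2)_+$, Relation~\eqref{conc} gives
\[
\|\beta_{j+1}(0)\|_2\le CW_j^{-\alpha/2}t_{j+1}+C\exp\big(-cW_j^{\alpha/2}\big)\le t_{j+1}/2
\]
when $W_0$ is large. This proves~\eqref{defect}.

\medskip\noindent
\emph{Step 2. Smoothing a set.} Write $f=\int_0^1\ind{f>t}\,dt$. The quantity $|\nabla^of|$ is additive in this decomposition, so it suffices to prove~\eqref{Poin} for $f$ with values in $\{0,1\}$. Put $g=|\nabla^of|$. Fix an edge $e^\circ\ni0$, and define functions on $\Z^{d+1}$ by
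\[
f_0(u,i)=f_{u+e^\circ}(i),\qquad f_{j+1}=\Big(\frac{\A_jf_j-\eta_j}{1-2\eta_j}\Big)_+\wedge1 .
\]
Let $|\nabla f_j|(x)$ be the sum of the absolute values of the $d+1$ forward differences at $x$. We control the following perimeter density, which also penalizes intermediate values,
\[
\Pi_j=\max\big(|\nabla f_j|,\ W_j^{-1}\ind{0<f_j<1}\big).
\]
With $g_0(u,i)=(d+1)\sum_{l=0}^dg(u+\mathbf e_l,i)$, we claim that
\begin{equation}\label{perim}
\Pi_j\le2\A_{j-1}\cdots\A_0\,g_0+d\beta_j^2 .
\end{equation}
By Assumption~T,
\begin{equation}\label{adjacent}
|f_0(u+\mathbf e_l,i)-f_0(u,i)|\le\osc_uf(i)+\osc_{u+\mathbf e_l}f(i).
\end{equation}
If one of these two sites is closed, then $\beta_0(u,i)=1$. Hence $\Pi_0\le g_0+d\beta_0^2$.

Fix $x$ and let $y=\A_jf_j(x)$. At every site, $\min(y,1-y)\le|f_j-y|+\ind{0<f_j<1}$. Average this over $\Lambda_{W_j}(x)$, and use the ordinary $L^1$ Poincar\'e inequality of the cube, whose constant is at most $W_j$. We find
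\begin{equation}\label{iso}
\min(y,1-y)\le2W_j\A_j\Pi_j(x).
\end{equation}
Suppose that $\Pi_{j+1}(x)>0$. The function $\A_jf_j$ varies by at most $1/W_j\le\eta_j/2$ between neighbors, so $\min(y,1-y)\ge\eta_j/2$. By~\eqref{iso}, $\A_j\Pi_j(x)\ge1/W_{j+1}$. This has two consequences at the point $x$,
\[
(1-2\eta_j)\Pi_{j+1}\le\A_j\Pi_j\quad\text{and}\quad2dt_j^2\le d\eta_j\A_j\Pi_j .
\]
Thus, if $\Pi_j\le g_j+d\beta_j^2$ everywhere for some $g_j\ge0$, Relation~\eqref{split} gives
\[
(1-2\eta_j)(1-d\eta_j)\Pi_{j+1}\le\A_jg_j+\tfrac d2\beta_{j+1}^2 .
\]
This inequality is trivial where $\Pi_{j+1}=0$. With~\eqref{prod}, Claim~\eqref{perim} follows by induction.

\medskip\noindent
\emph{Step 3. Summing over the scales.} Let $\Lambda$, $\Lambda'$ and $\Lambda''$ be the cubes with corner $0$ and sides $W$, $\lfloor3W/2\rfloor$ and $2W$. By~\eqref{perim}, for $j\le J$,
\[
\av{\Pi_j}_{\Lambda'}\le C\av g_{\Lambda''}+d\av{\beta_j^2}_{\Lambda'} .
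\]
With $y$ as above, $|f_{j+1}(x)-y|\le\min(y,1-y)$. Also $\av{|\A_jf_j-f_j|}_\Lambda\le CW_j\av{|\nabla f_j|}_{\Lambda'}$. By~\eqref{iso} and the ordinary Poincar\'e inequality,
\[
\av{|f_{j+1}-f_j|}_\Lambda\le CW_j\av{\Pi_j}_{\Lambda'},\qquad\av{\big|f_J-\av{f_J}_\Lambda\big|}_\Lambda\le CW\av{\Pi_J}_{\Lambda'} .
\]

The first scales are treated separately, by waiting for an open site. Let $I(u,i)$ be the indicator that the sites $(u,i+t)$, $0\le t<\sqrt W$, are all closed. By~\eqref{LLN}, $\E I\le CW^{-1/8}$. Moreover
\[
\osc_uf(i)\le\sum_{0\le t<\sqrt W}g(u,i+t)+I(u,i).
\]
Let $j_0\le J$ be the last index with $W_{j_0}^{d+1}\le W^{1/16}$. If $f_0$ is constant on $\Lambda_{W_{j_0}}(x)$, then $f_{j_0}(x)=f_0(x)$. So $|f_{j_0}-f_0|(x)$ is at most the sum of $|\nabla f_0|$ on this cube. With~\eqref{adjacent} and $|f_e(i)-f_0(u,i)|\le\osc_uf(i)$ for $e\ni u$, we get
\[
\av{|f-f_{j_0}|}_\Lambda\le CW^{1/16}\big(\sqrt W\av g_{\Lambda''}+\av I_{\Lambda''}\big).
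\]

Adding these estimates bounds the mean distance from $f$ to the constant $\av{f_J}_\Lambda$. The left side of~\eqref{Poin} is at most twice this distance. The total coefficient of $\av g_{\Lambda''}$ is at most $CW$, which fixes $C_P$, and the other terms do not depend on $f$. By~\eqref{defect},
\[
\E Z_W(0)\le C\Big(W^{-1/16}+\sum_{j\ge j_0}W_jt_j^2+Wt_J^2\Big)\le C\Big(W^{-1/16}+\sum_{j\ge j_0}\eta_j^2+\eta_J\Big).
\]
Both $W_{j_0}$ and $W_J$ are at least a fixed positive power of $W$, and $\eta_j\le4W_j^{-\alpha}$. The proposition follows.
\end{proof}

\subsection{The Critical Dimension}
We record how the dissipation controls $\nabla^o$. For two solutions, write $|\nabla^o\phi|$ for the quantity associated to the field $(\phi_e(in))$. Let $\mathcal D(u,i)$ be the sum of $D_{v,k}$ over $k$ in block $i$ and over the urns $v$ sharing an edge with $u$, including $u$. Suppose that $(u,i)$ is closed, or that the unprimed solution has $a_{u,k}\ge1/2$ for some $k$ in block $i$. Then~\eqref{timevar} and~\eqref{ellip} give
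\begin{equation}\label{grad}
|\nabla^o\phi|(u,i)\le C\Big(\sqrt{n\mathcal D(u,i)}+\mathcal D(u,i)+\lambda\ind{(u,in+1)\in\mathcal S}\Big).
\end{equation}
The indicator can be inserted because $\osc_u\phi(in)=0$ when $(u,in+1)\notin\mathcal S$.

\begin{lemma}\label{dimtwo}
For $d=2$, the assumption of Lemma~\ref{memory} holds for some $\gamma>1/2$.
\end{lemma}
\begin{proof}
Let $\kappa$ be given by Proposition~\ref{renorm} for the exponent $11/20$, and put $\delta=\kappa/24$. We show that $w=w^S$ satisfies $\|w(S)\|_2^2\le CS^{1/2-2\delta/3}$. By~\eqref{apriori} and~\eqref{contr}, we may assume that $S$ is large and that $L\ge S^{1/5}$. The same relations give $\|w(k)\|_4\le CS^{1/4}$ for all $k$. Set
\[
n=\lceil S^{1/12}\rceil,\qquad W=\min(\lfloor S^{1/3}\rfloor,L),\qquad K=S^{1/4+\delta}.
\]
For $s\le W^2$ we have $\mathcal V(sn)\le C(sn)^{-1/2}\le s^{-11/20}$. Hence $\E Z_W\le CS^{-\kappa/5}$.

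We use the linear case. By Proposition~\ref{energy} and Lemma~\ref{memory}, the mean of
\[
\E D_{0,k}+\E(a_{0,k}-a^*_{0,k})^2
\]
over $S/2<k\le S$ is at most $CS^{-1/2}$. Since $Wn=o(S)$, a bound of the same form holds on some $2W$ consecutive blocks inside this range. Let $x=(0,i)$, where $i$ is the first of these blocks, and let $\Lambda=\Lambda_W(x)$.

View $w$ as the field $(w_e(in))$, and let $\widetilde w$ be its projection on $[-K,K]$. If the condition for~\eqref{grad} fails at a site $(u,i')$, then $|a_{u,k}-a^*_{u,k}|\ge1/2$ for some $k$ in block $i'$. At such a site we bound the oscillation of $\widetilde w$ by $2K$. This gives
\[
\E\av{|\nabla^o\widetilde w|}_{\Lambda_{2W}(x)}\le C\big(nS^{-1/4}+KnS^{-1/2}\big)\le CnS^{-1/4+\delta}.
\]
Next, $\E\av{|w-\widetilde w|}_\Lambda\le CS/K^3$ by the bound on the fourth moment. Finally, $w(k)$ is the difference of two centered fields, each distributed as a mixture of flat starts of age at most $5S$. So~\eqref{box} gives $\E|\av w_\Lambda|\le CS^{1/6}$. Applying~\eqref{Poin} to $(\widetilde w+K)/(2K)$, we obtain
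\[
\E\av{|w|}_\Lambda\le C\big(S^{1/4-3\delta}+S^{1/6+\delta}+KS^{-\kappa/5}\big)\le CS^{1/4-\delta}.
\]
By~\eqref{contr}, $\|w(S)\|_1\le CS^{1/4-\delta}$. H\"older's inequality $\|w\|_2^2\le\|w\|_1^{2/3}\|w\|_4^{4/3}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThPoin}]
By Lemmas~\ref{memory} and~\ref{dimtwo}, in every dimension $d\ge2$ we have $\mathcal V(s)\le Cs^{-\gamma}$ for some $\gamma>1/d$. If $n$ is a large constant, then $\mathcal V(sn)\le s^{-\gamma}$ for all $s$, and Proposition~\ref{renorm} applies.
\end{proof}

From now on $n$, $C_P$ and $\kappa$ are the constants of Theorem~\ref{ThPoin}.

\section{Stability of a Typical Trajectory}\label{SecStab}
Relation~\eqref{ellip} involves the activities of one solution only. A typical solution can therefore be compared with an arbitrary one.

\begin{prop}[Stability]\label{stab}
For $\eps\in(0,1/4)$ there are integers $K$, $\ell_*$ and a number $\delta>0$ with the following property. Let $L\ge\ell_*$, let $M\ge\log N$ be an integer, and put
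\[
H=nKL(L+M),\qquad B=[0,\ell_*)^d .
\]
Consider the data formed by a state at level $-H$ and a noise on the levels $(-H,0]$. There is a set $\mathcal G$ of data, of probability at least $1-\eps/10$ for the stationary solution, such that the following holds. If $\theta$ has its data in $\mathcal G$, if $\theta'$ is any solution, and if on these levels
\[
|\xi|_2^2\le\delta M,\qquad\max_zE_z\le\frac M{4r},\qquad\max_{-H\le k\le0}|X(k)|_\infty\vee|X'(k)|_\infty\le\frac M4,
\]
then
\[
\min_{u\in B}\big(Y'_u(0)-Y_u(0)\big)\le5\eps M\quad\text{and}\quad\max_{u\in B}\big(Y'_u(0)-Y_u(0)\big)\ge-5\eps M .
\]
\end{prop}
\begin{proof}
We prove the first inequality. The second is obtained by replacing $w$ by $-w$. Open sites refer to $\theta$. In this proof $C$ may depend on $\eps$, but not on $K$, $\ell_*$ or $\delta$, which are chosen at the end.

Shift $\theta'$ so that $\overline w(-H)=0$. By~\eqref{mass}, if $\delta$ is small in terms of $K$,
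\begin{equation}\label{meanw}
|\overline w(k)|\le\sqrt{H/N}\,|\xi|_2\le\sqrt{2nK\delta}\,M\le\eps M .
\end{equation}
Hence $|w(k)|_\infty\le3M/4$. In both solutions, $T_{u,k}$ lies between $\min_{e\ni u}\theta_e(k-1)$ and $\min_{e\ni u}\theta_e(k)$. For $\theta$, these two numbers differ by at most $M/4$, by~\eqref{mass}. So all the $\tau_z$, and therefore all the $\win$ and $\wout$, belong to $[-M,M]$.

\medskip\noindent
\emph{Step 1. Scales and truncations.} Let $\nu=\kappa/(2d)$ and
\[
\ell_j=\lfloor2^{-j}L\rfloor,\qquad\rho_j=\ell_j^{1+\nu},\qquad s_j=K\ell_j(\ell_j+M),\qquad\sigma_j=\sum_{-s_jn<k\le0}|\xi_k|_2 .
\]
Note that $s_0n=H$ and $s_{j+1}\le s_j/2$. Let $J$ be the last index with $\ell_J\ge\ell_*$. For $0\le j\le J+1$, we use the truncated case with
\[
b^j_e=c_j+M\,\mathrm{dist}(0,e)/\rho_j,\qquad\lambda_j=CM/\rho_j,
\]
and write $\phi^j$, $\widehat\phi^j$, $\mathcal S_j$ for the associated objects. The constants $c_j$ are defined inductively by $c_0=2\eps M$ and
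\[
c_{j+1}=c_j+2\cdot3^{d/2}y_j,\qquad y_j^2=\ell_j^{-d}\max_{-s_{j+1}n<k\le0}\sum_u\big(\widehat\phi^j_{u,k}\big)^2 .
\]
We also put $y_{-1}=M$.

All the balls of $\mathcal S_j$ are within distance $C\rho_j$ of the origin. We have $b^{j+1}\ge b^j+c_{j+1}-c_j$ and $\ell_j\le3\ell_{j+1}$. By Chebyshev's inequality, for $1\le j\le J+1$,
\begin{equation}\label{sparse}
\mathcal S_j\text{ has at most }\ell_j^d/4\text{ balls at each level of }(-s_jn,0].
\end{equation}
The set $\mathcal S_0$ has at most $\ell_0^d$ balls per level. By~\eqref{meanw} and $w\ge-M$, at each level a fraction at least $\eps/2$ of the edges satisfies $w_e\le2\eps M$. Hence, for all $0\le j\le J$, the field $(\phi^j_e(in))$ vanishes on a fraction at least $\eps/2$ of every cube of side $\ell_j$ whose blocks lie in $[-s_j,0)$.

The randomness enters through
\[
\zeta_j=\frac1{s_j\ell_j^d}\sum_{u}\Big(\sum_{-s_j\le i\le-2\ell_j}Z_{\ell_j}(u,i)+\sum_{-s_jn<k\le0}\big(E_{u,k}-\ell_j^{\nu/2}\big)_+\Big).
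\]
Here $u\in V$ ranges over the urns within distance $C_0\rho_j$ of the origin. The constant $C_0$ is such that these urns include the corners of all boxes of side $\ell_j$ containing an urn of $\mathcal S_j$. The variable $\zeta_j$ is a function of the data of $\theta$. For the stationary solution, Theorem~\ref{ThPoin} gives $\E\zeta_j\le C\ell_j^{d\nu-\kappa}=C\ell_j^{-\kappa/2}$. We set
\[
\mathcal G=\Big\{\sum_{j=0}^J\sqrt{\zeta_j}\le\ell_*^{-\kappa/8}\Big\},
\]
so that $\P(\mathcal G^c)\le C\ell_*^{-\kappa/8}$ by Markov's inequality.

\medskip\noindent
\emph{Step 2. One scale.} We show that, for $0\le j\le J$,
\begin{equation}\label{step}
\ell_j^dy_j^2\le\frac CK\ell_j^dy_{j-1}^2+C\,\Xi_j,\quad\text{where}\quad\Xi_j=\sigma_j^2+KM^2\ell_j^d\big(\ell_j^{-\nu/2}+\zeta_j\big).
\end{equation}
We drop the index $j$. Let $\Psi(y)=y^2/(1+y)$ for $y\ge0$. This function is convex, and $0\le\Psi'\le1$, $(\Psi')^2\le4\Psi$ and $\min(y,y^2)\le2\Psi(y)$. Moreover
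\begin{equation}\label{Psi}
s\,\Psi(M/\ell)=KM^2,\qquad s\,\Psi(\lambda)\le CKM^2\ell^{-\nu}.
\end{equation}
On the levels $(-sn,0]$, the error term of Proposition~\ref{energy} is at most
\[
2\Psi(\lambda)\sum_{z\in\mathcal S}\Big(\ell^{\nu/2}+\big(E_z-\ell^{\nu/2}\big)_+\Big)+\lambda\ell^{d/2}\sigma\le C\,\Xi,
\]
because $\mathcal S$ has at most $\ell^d$ balls per level. Also $|\phi(-sn)|_2^2\le C\ell^dy_{j-1}^2$. On these levels, therefore,
\begin{equation}\label{total}
\max_k\sum_u\widehat\phi_{u,k}^2+\sum_zD_z\le C\,\mathcal I,\quad\text{where}\quad\mathcal I=\ell^dy_{j-1}^2+\Xi .
\end{equation}

Put $f_e(i)=\Psi(\phi_e(in)/\ell)$ and $\Sigma=\sum_{i=-s}^0\sum_ef_e(i)$. Let $x=(u,i)$ with $-s\le i\le-2\ell$. The field $f$ vanishes on a fraction at least $\eps/2$ of $\Lambda_\ell(x)$. Applying~\eqref{Poin} to $f/\Psi(M/\ell)$, we get
\[
\frac\eps2\av f_{\Lambda_\ell(x)}\le C_P\ell\av{|\nabla^of|}_{\Lambda_{2\ell}(x)}+\frac{KM^2}sZ_\ell(x).
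\]
The last term can be omitted if $f$ vanishes on $\Lambda_\ell(x)$. Sum these inequalities over $u\in V$ and $i$. At most $3\ell+1$ values of $i\in[-s,0]$ are not fully covered by the cubes. Each of them contributes at most $C\mathcal I/\ell^2$ to $\Sigma$, by~\eqref{total} and $\Psi(y)\le y^2$. Hence
\[
\Sigma\le C\ell\sum_{-s\le i<0}\sum_u|\nabla^of|(u,i)+C\,\mathcal I .
\]

Let $h(u,i)$ be the maximum of $\Psi'(\phi_e(i'n)/\ell)$ over $e\ni u$ and $i'\in\{i,i+1\}$. Then $h\le1$, $\sum h^2\le C\Sigma$ and $\ell|\nabla^of|\le h|\nabla^o\phi|$. Relation~\eqref{grad} holds at every site. With Young's inequality, it gives for any $\eta>0$
\[
\ell|\nabla^of|(u,i)\le\eta\,h(u,i)^2+C_\eta\Big(\mathcal D(u,i)+\Psi(\lambda)\ind{(u,in+1)\in\mathcal S}\Big).
\]
For $\eta$ small the first term is absorbed. By~\eqref{total} and~\eqref{Psi}, we conclude that $\Sigma\le C\mathcal I$.

Since $\phi\le M$, we have $\phi_e(in)^2\le(s/K)f_e(i)$. So some $i\in[-s,-s/2]$ satisfies $|\phi(in)|_2^2\le C\mathcal I/K$. Proposition~\ref{energy} on the levels $(in,0]$, which contain $(-s_{j+1}n,0]$, gives~\eqref{step}.

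\medskip\noindent
\emph{Step 3. Conclusion.} For a level $k$, let $j(k)$ be the last $j\le J$ with $k>-s_jn$. By the Cauchy--Schwarz inequality,
\[
\sum_{j\le J}\frac{\sigma_j}{\ell_j^{d/2}}\le C\sum_k\frac{|\xi_k|_2}{\ell_{j(k)}^{d/2}}\le C|\xi|_2\Big(\sum_{j\le J}\frac{s_j}{\ell_j^d}\Big)^{1/2}\le C\sqrt{K\delta}\,M .
\]
The last inequality uses $s_j/\ell_j^d\le K(1+M/\ell_j)$, which holds because $d\ge2$, and $J+1\le C\log N\le CM$. Take square roots in~\eqref{step} and sum over $j$. For $K$ large we obtain, on $\mathcal G$,
\[
c_{J+1}-c_0\le C\sum_{j=0}^Jy_j\le CM\Big(K^{-1/2}+\sqrt{K\delta}+\sqrt K\big(\ell_*^{-\nu/4}+\ell_*^{-\kappa/8}\big)\Big).
\]
Choose $K$ large, and then $\delta$ small and $\ell_*$ large. This ensures $c_{J+1}\le3\eps M$ and $\P(\mathcal G^c)\le\eps/10$.

By~\eqref{sparse}, some urn $u\in[0,\ell_{J+1})^d\subset B$ has $(u,0)\notin\mathcal S_{J+1}$. For all $e\ni u$, and $\ell_*$ large,
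\[
w_e(0)\le b^{J+1}_e\le3\eps M+CM\ell_*^{-\nu}\le4\eps M .
\]
With~\eqref{meanw}, this gives $Y'_u(0)-Y_u(0)\le5\eps M$.
\end{proof}

\section{The Gap}\label{SecGap}
\subsection{Equilibrium}
\begin{theorem}[Equilibrium Fluctuations]\label{ThEq}
Under $\pi$, $\|X\|_p\le Cp$ for all $p\ge\log N$.
\end{theorem}
\begin{proof}
Let $\Theta=1\vee\sup_{p\ge\log N}\|X^*\|_p/p$. By Proposition~\ref{moments}, $\Theta\le CN$. Fix $\eps\in(0,1/4)$, to be chosen later, and take $K$, $\ell_*$, $\delta$ and $B$ from Proposition~\ref{stab}. Here $C$ does not depend on $\eps$, and $L$ is large in terms of $\eps$. Put $\delta'=\min(\delta/36,\eps/200)$. We may assume that $\Theta\ge2/\delta'$.

Let $p\ge\log N$ and $M=\lceil8re^{10}\Theta p\rceil$, with the corresponding $H$ and $\mathcal G$. Let $\mathcal B$ be the event that $|X^*(k)|_\infty\le M/8$ for $-H\le k\le0$, and that $E_z\le M/(4r)$ on the levels $(-H,0]$. We have $(|\mathcal E|+N)(H+1)\le C_\eps N^{5/2}p\le e^{4p}$. Markov's inequality and a union bound give $\P(\mathcal B^c)\le e^{-p}$.

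The event $\mathcal B$ is translation-invariant. On it, $Y^*(0)$ has sum zero and is at least $-M/8$. So a fraction at least $\eps$ of the urns satisfies $Y^*_u(0)\le\eps M$, and
\[
\P\big(\mathcal B\cap\{Y^*_0(0)\le\eps M\}\big)\ge\eps/2 .
\]
By~\eqref{path} and Lemma~\ref{potential}, the oscillation of $Y^*(0)$ on $B$ has mean at most $C\ell_*^d$. For $L$ large, the event
\[
\mathcal G_+=\mathcal G\cap\mathcal B\cap\Big\{\max_{u\in B}Y^*_u(0)\le2\eps M\Big\}
\]
thus has probability at least $\eps/4$. The state $X^*(-H)$ is independent of the subsequent noise $E$. By Fubini's theorem, there is a deterministic state $x^0$ such that the set $\mathcal A=\{E^0:(x^0,E^0)\in\mathcal G_+\}$ has probability at least $\eps/4$.

Apply~\eqref{Tal} with $x=\delta'M$. Outside an event of probability at most $e^{-p}+4\eps^{-1}e^{-\delta'M}\le2e^{-p}$, the event $\mathcal B$ holds and $E=E^0+\xi+\xi^1$ as in~\eqref{Tal}. Let $\theta$ be the solution with data $(x^0,E^0)$, and let $\theta'$ be the solution with data $(X^*(-H),E^0+\xi)$. By~\eqref{contr},
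\[
|X'(k)-X^*(k)|_\infty\le2|\xi^1|_1\le\eps M/8 .
\]
Since $|\xi|_2^2\le\delta M$, the pair $(\theta,\theta')$ satisfies the assumptions of Proposition~\ref{stab}. We deduce that $\min_{u\in B}Y^*_u(0)\le8\eps M$.

The symmetric argument bounds $\max_{u\in B}Y^*_u(0)$ from below. Therefore
\[
\P(\Gamma_B>C\eps\Theta p)\le4e^{-p}\quad\text{for all }p\ge\log N .
\]
By integration, $\|\Gamma_B\|_p\le C\eps\Theta p$ for these $p$. Relation~\eqref{local} now gives $\Theta\le C\ell_*^d+C\eps\Theta$. It remains to choose $\eps$ such that $C\eps\le1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\subsubsection*{Upper bound}
Let $p=\log N+x$. The allocation process is the solution with a flat start. Run it with the noise of the stationary solution. By~\eqref{mass} and~\eqref{contr}, $|X(k)-X^*(k)|_\infty\le|X^*(0)|_\infty$. Theorem~\ref{ThEq}, Markov's inequality and a union bound over the edges give, for every $k\ge0$,
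\begin{equation}\label{flat}
\P\big(|X(k)|_\infty>Cp\big)\le e^{-p}/8 .
\end{equation}

For $k$, $j\ge1$, let $\Omega(k,j)$ be the event that, at some time, one urn has fewer than $k$ balls while another has more than $k+j$. On this event $\min_e\theta_e(k+j)\le\max_e\theta_e(k)$ by~\eqref{Tbound}, and so
\[
\overline\theta(k+j)-\overline\theta(k)\le|X(k)|_\infty+|X(k+j)|_\infty .
\]
By~\eqref{mass}, the left side is $c_*/N$ times a sum of $jN$ independent exponential variables. It is at least $c_*j/2$ outside an event of probability $e^{-cjN}$. With $j=\lceil C'p\rceil$ and $C'$ large, Relation~\eqref{flat} gives $\P(\Omega(k,j))\le e^{-p}/2$ for every $k$.

After $m$ balls, the integer $k=\lfloor m/N\rfloor$ lies between the smallest and the largest load. If $\Gap(m)>2j+2$, then either $\Omega(k+1,j)$ occurs, or $k\ge j+2$ and $\Omega(k-j-1,j)$ occurs. The upper bound follows.

\subsubsection*{Lower bound}
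We use the coupon collector argument, as in~\cite{BF}. Let $m\ge N\log N$ and $m_0=\lfloor N\log N/(4r)\rfloor$. With probability at least $1-1/N$, we have $\Gap(m-m_0)\le C\log N$. Condition on a state with this property.

At least $cN$ urns then exceed the average load by at most $m_0/(2N)$. Among them, select at least $c'N$ urns, no two of which share an edge. Each is absent from the next $m_0$ edges with probability $q=(1-r/N)^{m_0}\ge N^{-1/3}$. Two of them are both absent with probability $(1-2r/N)^{m_0}\le q^2$. By Chebyshev's inequality, with probability at least $1-CN^{-2/3}$ one of these urns receives no ball. Its final load is at most $m/N-m_0/(2N)$, so that $\Gap(m)\ge c\log N$. \qed

\begin{thebibliography}{99}

\bibitem{ANS} D.~Alistarh, G.~Nadiradze, and A.~Sabour, \emph{Dynamic averaging load balancing on cycles}, arXiv:2003.09297.

\bibitem{ABKU} Y.~Azar, A.~Broder, A.~Karlin, and E.~Upfal, \emph{Balanced allocations}, SIAM J. Comput. \textbf{29} (1999), 180--200.

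\bibitem{BF} N.~Bansal and O.~Feldheim, \emph{The power of two choices in graphical allocation}, STOC 2022, arXiv:2106.06051.

\bibitem{BCSV} P.~Berenbrink, A.~Czumaj, A.~Steger, and B.~V\"ocking, \emph{Balanced allocations: the heavily loaded case}, SIAM J. Comput. \textbf{35} (2006), 1350--1385.

\bibitem{CT} M.~Crandall and L.~Tartar, \emph{Some relations between nonexpansive and order preserving mappings}, Proc. Amer. Math. Soc. \textbf{78} (1980), 385--390.

\bibitem{Dario} P.~Dario, \emph{Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models}, arXiv:2302.00547.

\bibitem{DG} E.~De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino \textbf{3} (1957), 25--43.

\bibitem{EK} S.~Ethier and T.~Kurtz, \emph{Markov processes: characterization and convergence}, Wiley, 1986.

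\bibitem{KP} K.~Kenthapadi and R.~Panigrahy, \emph{Balanced allocation on graphs}, SODA 2006, arXiv:cs/0510086.

\bibitem{Kra} D.~Kraizberg, \emph{Dynamic averaging on regular graphs}, arXiv:2607.00966.

\bibitem{Mau} B.~Maurey, \emph{Some deviation inequalities}, Geom. Funct. Anal. \textbf{1} (1991), 188--197.

\bibitem{MO} J.-C.~Mourrat and F.~Otto, \emph{Anchored Nash inequalities and heat kernel bounds for static and dynamic degenerate environments}, J. Funct. Anal. \textbf{270} (2016), 201--228.

\bibitem{NS} A.~Naddaf and T.~Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. \textbf{183} (1997), 55--84.

\bibitem{Oke1} O.~Okechukwu, \emph{Local decisions, diffusive influence, and lower bounds for graphical balanced allocation}, arXiv:2609.38726.

\bibitem{Oke2} O.~Okechukwu, \emph{Sharper bounds for graphical two-choice allocation}, arXiv:2611.01369.

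\bibitem{PTW} Y.~Peres, K.~Talwar, and U.~Wieder, \emph{Graphical balanced allocations and the $(1+\beta)$-choice process}, Random Structures Algorithms \textbf{47} (2015), 760--775.

\bibitem{SR} W.~Sun and Ph.~Robert, \emph{Analysis of large urn models with local mean-field interactions}, arXiv:1802.05064.

\bibitem{Tal} M.~Talagrand, \emph{A new isoperimetric inequality and the concentration of measure phenomenon}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. \textbf{1469}, Springer, 1991, 94--124.

\end{thebibliography}

\end{document}
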